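\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1}\ }
\newcommand{\remark}[1]{\medskip\noindent\textbf{Remark #1}\ }

\begin{document}

\title{Complex exponential moments of self-intersection local times and analyticity of the density of states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate exponential moments of self-intersection local times for complex values of the parameters. We deduce that the density of states of a Schr\"odinger operator with a Gaussian potential is real analytic, at every strength of the disorder, in the following cases: on the whole line for the planar white noise, and at all positive energies for a class of fields with exponentially decaying correlations in dimensions two and three, which includes the massive free field. We also prove that the renormalized self-intersection local time of the fractional Brownian motion has a smooth density whenever $Hd<\frac32$, and that this density is analytic if and only if $Hd\geq1$.
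\end{abstract}

\section{Introduction}

This paper deals with exponential moments of self-intersection local times in the complex domain. We use them to prove regularity of the density of states of random Schr\"odinger operators at arbitrary disorder, and regularity of the law of the self-intersection local time itself.

Let $B$ be a $d$-dimensional fractional Brownian motion with Hurst parameter $H$, let $p_\varepsilon$ be the centered Gaussian density with covariance $\varepsilon I_d$, and set
\begin{equation}\label{Leps}
L_\varepsilon=\int_0^T\int_0^t p_\varepsilon(B_t-B_s)\,ds\,dt .
\end{equation}
If $Hd<\frac32$, then $L_\varepsilon-E(L_\varepsilon)$ converges in $L^2$ to the \textit{renormalized self-intersection local time} $\widetilde L$, and the centering is needed exactly when $Hd\geq 1$. This is due to Varadhan \cite{Var} for the planar Brownian motion and to Hu and Nualart \cite{HN} in general. Real exponential moments were studied by Le Gall \cite{LG} and by Bass and Chen \cite{BC} in the planar Brownian case, and by Hu, Nualart and Song \cite{HNS}, by means of the Clark-Ocone formula, in the fractional case. See also \cite{CLRS}.

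There are two classical reasons to study these moments. For a negative parameter they are the partition functions of the Edwards polymer model \cite{Var,GOSS}. For a positive parameter they are averages of Feynman-Kac functionals of a Gaussian potential $V$ (see \cite{HNS2}), and in particular they give the Laplace transform of the integrated density of states $N$ of $-\frac12\Delta+V$. Real parameters control the tails of $N$ and of the law of $\widetilde L$. Local regularity depends on complex parameters, where cancellations have to be taken into account.

Whether $N$ is smooth at every strength of the disorder is a well-known question; for the lattice Anderson model it is Problem 12C in Simon's list \cite{Si}. Wegner's estimate \cite{We}, proved for Gaussian potentials on $\R^d$ in \cite{FHLM}, shows that $N$ is locally Lipschitz, with a constant that blows up when the disorder tends to zero. The bounds in \cite{HKS}, which are uniform at weak disorder, give H\"older continuity. Higher regularity is known in dimension one \cite{ST}, at large disorder or in a regime of localization \cite{CFS,BCKP,DKM}, for Cauchy potentials \cite{Ll}, on trees \cite{AK} and for band matrices \cite{DPS}. We know of no such result for a Gaussian potential with short-range correlations, at weak disorder, in dimension $d\geq2$. We prove the following.

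\begin{itemize}
\item[(i)] For the planar white noise of intensity $\sigma$, the density of states is
\[
N'(\lambda)=\frac1{2\pi}P(S-\sigma^2\ell\leq\lambda),
\]
where $\ell$ is the renormalized self-intersection local time of the Brownian bridge and $S$ is an independent stable random variable of index one. Hence $N'$ is increasing and real analytic on $\R$ (Theorem \ref{white}).

\item[(ii)] For the Gaussian field with spectral density $\sigma^2(m^2+|k|^2)^{-\nu}$, where $0<\nu<2$ if $d=2$ and $\frac12<\nu\leq1$ if $d=3$, the density of states is real analytic on $(0,\infty)$ for every $\sigma>0$. As $\sigma\to0$ it converges there, with all its derivatives, to the free one. If $d=2$ it is smooth on all of $\R$ (Theorem \ref{main}).

\item[(iii)] For $Hd<\frac32$, the law of $\widetilde L$ has a smooth density, which is real analytic on $\R$ if and only if $Hd\geq1$ (Theorem \ref{fbm}).
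\end{itemize}

Our main result is (ii). It covers the continuous planar field with covariance $e^{-m|x|}$. It also covers the three-dimensional massive free field at weak disorder, where the states of positive energy are expected to be extended. It does not solve the lattice problem, and for $d=3$ it says nothing about negative energies. In (i), the function $N$ was constructed by Matsuda \cite{Ma}, who related its Laplace transform to $\ell$; see \cite{GP} for related Feynman-Kac formulas. What we add is the inversion of that transform. Concerning (iii), the Malliavin regularity of $\widetilde L$ was studied in \cite{HN2,BG}. The usual criteria for densities are not available in general, because $\widetilde L\notin\mathbb D^{1,2}$ already for the planar Brownian motion \cite{AHZ}.

The proof of (ii) combines two old ideas. The first is complex scaling \cite{AC}, which we apply to the covariance of the potential and not to its realizations. Dilations of Gaussian potentials were used for other spectral questions in \cite{DS}. The second is interpolation between a positive semigroup and a unitary group, as in Stein \cite{St}. Here the positive endpoint is the Edwards model. The proof of (iii) uses local nondeterminism, as in \cite{HNS}, and the symmetrization of G\"otze \cite{Go}.

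Section 2 fixes the notation. Section 3 contains the basic inequality for complex exponential moments, and Section 4 applies it to the density of states. Section 5, which is independent of the previous ones, treats the fractional Brownian motion. Some technical lemmas are proved in the Appendix.

\section{Preliminaries on self-intersections and the density of states}

In Sections 2--4 we assume $d\geq2$, and $b$ is the standard Brownian bridge in $\R^d$ with $b_0=b_1=0$. For a continuous path $x$ on $[0,1]$ and an even measure $\mu$ on $\R^d$, put
\[
I_\mu(x)=\frac12\int_{\R^d}\Big|\int_0^1e^{ik\cdot x_s}ds\Big|^2\mu(dk).
\]
If $\mu$ is finite, then $I_\mu(x)=\int_0^1\int_0^t\widehat\mu(x_t-x_s)\,ds\,dt$. The self-intersection local time corresponds to $\mu=(2\pi)^{-d}dk$. We identify measures with their densities. An even complex measure $\mu$ is called \textit{admissible} if $|\mu|\leq\mu_0+c|k|^{a-d}dk$ for some finite measure $\mu_0$, some $c>0$ and some $a\in(0,2)$. In that case $I_{|\mu|}(rb)$ has all exponential moments for each $r>0$, by Lemma \ref{expint}.

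Let $V$ be a continuous centered stationary Gaussian field with spectral measure $\mu$. The \textit{integrated density of states} $N(\lambda)$ of $-\frac12\Delta+V$ is the almost sure limit, in large cubes, of the number of Dirichlet eigenvalues below $\lambda$ per unit volume. Its derivative is the \textit{density of states}. We write $N_0$ when $V=0$. Pastur's formula (see \cite{PF}) states that for $t>0$
\begin{equation}\label{pastur}
\Lambda(t):=\int_\R e^{-t\lambda}dN(\lambda)=(2\pi t)^{-d/2}E\exp\big(t^2I_\mu(\sqrt t\,b)\big).
\end{equation}
If $\mu\geq0$ is admissible but infinite, $V$ is a random distribution. The field $V*p_{\varepsilon/2}$ has spectral measure $e^{-\varepsilon|k|^2/2}\mu$. By monotone convergence and the continuity theorem for Laplace transforms, its integrated density of states converges as $\varepsilon\to0$ to a function $N$ that satisfies (\ref{pastur}). We take this limit as the definition of $N$. For the construction of the operators themselves see \cite{Ma,MZ}.

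For $\mu$ admissible and $z>0$, define $Z(z,\mu)=E\exp(-I_\mu(\sqrt z\,b))$. Expanding the exponential gives
\begin{equation}\label{series}
Z(z,\mu)=\sum_{n=0}^\infty\frac{(-1)^n}{2^nn!}\int_{\R^{nd}}\int_{[0,1]^{2n}}e^{-zv_n/2}\,ds\,dt\,\mu^{\otimes n}(dk),
\end{equation}
where $v_n$ is the variance of $\sum_jk_j\cdot(b_{t_j}-b_{s_j})$. Thus
\begin{equation}\label{vn}
v_n=\int_0^1|\Pi(r)-\overline\Pi|^2dr,\qquad \Pi(r)=\sum_{j=1}^nk_j(\mathbf 1_{r<t_j}-\mathbf 1_{r<s_j}),\qquad \overline\Pi=\int_0^1\Pi(r)dr .
\end{equation}
We use (\ref{series}) as the definition of $Z(z,\mu)$ for $\re z>0$. The series and the integrals converge absolutely, being dominated by those of $Z(\re z,-|\mu|)<\infty$. Consequently, $Z$ is jointly holomorphic in $z$ and in any parameter on which the density of $\mu$ depends holomorphically, provided $|\mu|$ is locally dominated by an admissible measure. Under the same domination we may pass to pointwise limits of the density.

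The letters $c$ and $C$ denote positive constants that may change from line to line.

\section{Exponential moments with complex parameters}

The next theorem shows that the argument of the diffusion coefficient can be traded against the argument of the interaction. The bound does not depend on the size of either.

\begin{theorem}\label{sector}
Let $\mu=e^{i\phi}|\mu|$ be admissible, with $\phi$ real and even, and let $\delta>0$. If
\[
|\arg z|+\sup_k|\phi(k)|\leq\frac\pi2-\delta,
\]
then $|Z(z,\mu)|\leq\big(\sin\frac\delta2\big)^{-d/2}$.
\end{theorem}

\begin{proof}
We treat two extreme cases and then interpolate.

\step{1} If $z>0$ and $|\phi|\leq\frac\pi2$, then $\re I_\mu\geq0$. Hence
\begin{equation}\label{end1}
|Z(z,\mu)|\leq1 .
\end{equation}

\step{2} We claim that if $\mu\geq0$ and $\re z>0$, then
\begin{equation}\label{end2}
|Z(z,\mu)|\leq(|z|/\re z)^{d/2}.
\end{equation}
Assume first that $\mu$ is supported by a finite subset of $\frac{2\pi}R\Z^d$. Let $V$ be the real stationary Gaussian trigonometric polynomial on the torus $(\R/R\Z)^d$ with spectral measure $\mu$. By Trotter's formula, $e^{z\Delta/2-iV}$ is the strong limit of $(e^{z\Delta/2n}e^{-iV/n})^n$. The operators $e^{-iV/n}$ are unitary, so H\"older's inequality for Schatten norms bounds the trace norm of this product by $\Tr e^{(\re z)\Delta/2}$. The trace norm is lower semicontinuous under strong limits, and therefore
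\begin{equation}\label{trace}
|\Tr e^{z\Delta/2-iV}|\leq\Tr e^{(\re z)\Delta/2}.
\end{equation}
Expand the trace on the left in its Dyson series. The term of order $n$ is bounded by $\|V\|_\infty^n/n!$ times the right-hand side, so we can take expectations term by term. By Wick's formula, in the Fourier basis, we obtain the series (\ref{series}) with $e^{-zv_n/2}$ replaced by
\[
\sum_{p\in\frac{2\pi}R\Z^d}\exp\Big(-\frac z2\int_0^1|p+\Pi(r)|^2dr\Big)=e^{-zv_n/2}\sum_{p\in\frac{2\pi}R\Z^d}e^{-z|p+\overline\Pi|^2/2}.
\]
Let $R$ tend to infinity through multiples of its initial value. By Poisson summation, the last sum divided by $R^d$ converges to $(2\pi z)^{-d/2}$, uniformly in $\overline\Pi$. Then (\ref{trace}) yields
\[
|(2\pi z)^{-d/2}Z(z,\mu)|\leq(2\pi\re z)^{-d/2},
\]
which is (\ref{end2}). A finite even positive measure is a weak limit of measures of this type with the same mass, and the integrands in (\ref{series}) are bounded and continuous. So (\ref{end2}) holds for finite $\mu$, and the general case follows by truncation and dominated convergence.

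\step{3} Set $x_0=\frac\pi2-\frac\delta2$ and $y=\sup|\phi|$. By Step 2 we may assume $y>0$. The hypothesis implies
\[
\frac{|\arg z|}{x_0}+\frac{2y}\pi<1 .
\]
Hence there are smooth real functions $h_1,h_2$ on the unit circle, with disjoint supports, such that $|h_1|\leq x_0$, $0\leq h_2\leq\pi/(2y)$, the mean of $h_1$ is $\arg z$, and the mean of $h_2$ is $1$. Let $u$ and $w$ be holomorphic in the unit disc and continuous on its closure, with $\im u=h_1$ and $\im w=h_2$ on the circle, and with $u(0)=\log z$, $w(0)=i$. Since $|\im u|\leq x_0<\frac\pi2$, the function
\[
F(\zeta)=Z\big(e^{u(\zeta)},\,e^{w(\zeta)\phi}|\mu|\big)
\]
is holomorphic in the disc and continuous on its closure, and $F(0)=Z(z,\mu)$. At a boundary point where $h_1=0$, (\ref{end1}) gives $|F|\leq1$. At a boundary point where $h_2=0$, (\ref{end2}) gives $|F|\leq(\cos x_0)^{-d/2}$. The maximum principle finishes the proof.
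\end{proof}

\section{Analyticity of the density of states}

We begin with the white noise $\xi$ on $\R^2$. Its spectral measure is not admissible, and the operator has to be renormalized. Fix $\sigma>0$ and let $N_\varepsilon$ be the integrated density of states of
\[
-\frac12\Delta+\sigma\,\xi*p_{\varepsilon/2}+\frac{\sigma^2}{2\pi}\log\frac1\varepsilon .
\]
By Lemma \ref{loop}, the random variables
\begin{equation}\label{ell}
\ell_\varepsilon=\int_0^1\int_0^tp_\varepsilon(b_t-b_s)\,ds\,dt-\frac1{2\pi}\log\frac1\varepsilon
\end{equation}
converge to a centered limit $\ell$. Let $S$ be independent of $\ell$, with the totally skewed stable law of index one given by
\[
E(e^{-tS})=\exp\Big(\frac{\sigma^2}{2\pi}\,t\log t\Big),\qquad \re t\geq0 .
\]

\begin{theorem}\label{white}
As $\varepsilon\to0$, $N_\varepsilon$ converges to a function $N$ such that
\begin{equation}\label{dos}
N'(\lambda)=\frac1{2\pi}P(S-\sigma^2\ell\leq\lambda),\qquad\lambda\in\R .
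\end{equation}
In particular, $N'$ increases strictly from $0$ to the free value $\frac1{2\pi}$, and it extends holomorphically to the strip $|\im\lambda|<\sigma^2/4$.
\end{theorem}

\begin{proof}
In the plane, $t^2p_\varepsilon(\sqrt t\,x)=t\,p_{\varepsilon/t}(x)$. Hence (\ref{pastur}) gives
\[
\int_\R e^{-t\lambda}dN_\varepsilon(\lambda)=\frac1{2\pi t}\exp\Big(\frac{\sigma^2}{2\pi}\,t\log t\Big)E\exp(\sigma^2t\,\ell_{\varepsilon/t}).
\]
By Lemma \ref{loop}, for all small $t>0$ this converges to
\[
\frac1{2\pi t}E\big(e^{-t(S-\sigma^2\ell)}\big)=\frac1{2\pi}\int_\R e^{-t\lambda}P(S-\sigma^2\ell\leq\lambda)\,d\lambda .
\]
The continuity theorem proves the convergence of $N_\varepsilon$ and (\ref{dos}). The law of $S$ has a positive density on $\R$, which gives the strict monotonicity. Finally, $|E(e^{iuS})|=e^{-\sigma^2|u|/4}$ for real $u$, and analyticity follows by Fourier inversion.
\end{proof}

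We now consider the centered Gaussian field with spectral density
\begin{equation}\label{matern}
f(k)=\sigma^2(m^2+|k|^2)^{-\nu},\qquad\sigma,m>0 .
\end{equation}
This density is admissible if $2\nu>d-2$. The correlations decay exponentially, and the field is continuous if $2\nu>d$. The covariance is a multiple of $e^{-m|x|}$ for $d=2$, $\nu=\frac32$, and a multiple of $e^{-m|x|}/|x|$ for $d=3$, $\nu=1$.

\begin{theorem}\label{main}
Let $N$ be the integrated density of states associated with (\ref{matern}).
\begin{itemize}
\item[(i)] Suppose that $d=2$ and $0<\nu<2$, or that $d=3$ and $\frac12<\nu\leq1$. Then $N$ is real analytic on $(0,\infty)$ and extends holomorphically to a sector $|\arg\lambda|<\gamma_0$, where $\gamma_0>0$ depends only on $d$ and $\nu$. As $\sigma\to0$, $N'$ converges to $N_0'$ uniformly on compact subsets of this sector.
\item[(ii)] If $d=3$ and $\frac12<\nu\leq1$, one can take $\gamma_0=\frac\pi2$, and $N'-N_0'$ is completely monotone on $(0,\infty)$.
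\item[(iii)] If $d=2$ and $0<\nu\leq2$, then $N\in C^\infty(\R)$.
\end{itemize}
\end{theorem}

\begin{proof}
Write $\Lambda(t)=(2\pi t)^{-d/2}G(t)$. By (\ref{pastur}), $G(t)=Z(t,-t^2f)$ for $t>0$.

\step{1} We continue $\Lambda$ analytically. For $t,\rho>0$, the substitution $k\mapsto k/\rho$ gives
\begin{equation}\label{scale}
G(t)=Z(t\rho^{-2},f_{t,\rho}),\qquad f_{t,\rho}(k)=-\sigma^2t^2\rho^{-d}\big(m^2+\rho^{-2}|k|^2\big)^{-\nu}.
\end{equation}
The right-hand side is holomorphic in $(\log t,\log\rho)$ on the convex domain
\[
|\arg\rho|<\frac\pi2,\qquad|\arg t-2\arg\rho|<\frac\pi2 .
\]
Its derivative in $\rho$ vanishes at the real points, and hence everywhere. So it does not depend on $\rho$, and (\ref{scale}) extends $G$ and $\Lambda$ holomorphically to the part $|\arg t|<\frac{3\pi}2$ of the Riemann surface of the logarithm. The extension satisfies $\Lambda(\bar t)=\overline{\Lambda(t)}$, and it coincides with the Laplace transform of $dN$ for $|\arg t|<\frac\pi2$. By dominated convergence, it is jointly continuous in $(t,\nu,\sigma)$, including at $\sigma=0$, where $G=1$.

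\step{2} In this step and the next we assume the hypotheses of (i), leaving out the case $d=3$, $\nu=1$. We can then choose $q$ with
\begin{equation}\label{q}
d-2<q<\frac{2+d-2\nu}3 .
\end{equation}
Put $\gamma_0=q\pi/4$ if $d=2$ and $\gamma_0=\pi/2$ if $d=3$. For $\arg t=\frac\pi2+\gamma$ with $0<\gamma\leq\gamma_0$, take $\rho=e^{i\theta}$ with $\theta=\gamma/q<\frac\pi2$. Then
\[
\arg(t\rho^{-2})=\frac\pi2-(2-q)\theta\geq0 .
\]
The argument of $-t^2$ is $2q\theta$, and that of $m^2+\rho^{-2}|k|^2$ lies in $[-2\theta,0]$. Therefore
\[
(2q-d)\theta\leq\arg f_{t,\rho}(k)\leq(2q-d+2\nu)\theta .
\]
The two inequalities in (\ref{q}) say that $2q-d>-(2-q)$ and $2q-d+2\nu<2-q$. So Theorem \ref{sector} applies with $\delta=c\gamma$, and we obtain
\begin{equation}\label{left}
|\Lambda(t)|\leq C(\gamma|t|)^{-d/2}\leq C|\re t|^{-d/2},
\end{equation}
with $C$ independent of $\sigma$.

The function $G$ is bounded on $(0,2]$, by (\ref{pastur}), scaling and Lemma \ref{expint}. Hence, for $0<\re t\leq2$, we also have $|\Lambda(t)|\leq\Lambda(\re t)\leq C(\re t)^{-d/2}$. Now $\log|\Lambda|$ is subharmonic, and the averages of $\log(1/|\re t|)$ over discs of radius one are bounded above. It follows that $\Lambda$ is bounded on $\{|\re t|\leq1\}$ for large $|\im t|$. We conclude that $\Lambda$ is bounded on
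\begin{equation}\label{region}
\Big\{|t|\geq1,\ \re t\leq1,\ |\arg t|\leq\frac\pi2+\gamma_0\Big\}.
\end{equation}

\step{3} Let $\Gamma$ be the contour, oriented upwards, formed by the arc $\{|t|=1,\ |\arg t|\leq\frac\pi2+\gamma_0\}$ and the two rays $\{|t|\geq1,\ \arg t=\pm(\frac\pi2+\gamma_0)\}$. For $\lambda>0$,
\begin{equation}\label{invert}
\int_\R(\lambda-x)_+dN(x)=\frac1{2\pi i}\int_{1-i\infty}^{1+i\infty}e^{t\lambda}\Lambda(t)\frac{dt}{t^2}=\frac1{2\pi i}\int_\Gamma e^{t\lambda}\Lambda(t)\frac{dt}{t^2}.
\end{equation}
The first equality is Laplace inversion. The second holds because $e^{t\lambda}\Lambda(t)$ is bounded on (\ref{region}). The last integral is holomorphic for $|\arg\lambda|<\gamma_0$, and differentiating twice we get
\begin{equation}\label{Nprime}
N'(\lambda)=\frac1{2\pi i}\int_\Gamma e^{t\lambda}\Lambda(t)\,dt .
\end{equation}
The bound (\ref{left}) on the rays is uniform in $\sigma$. So we can let $\sigma\to0$ in (\ref{Nprime}) by dominated convergence. This proves (i), except for $d=3$, $\nu=1$.

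\step{4} Let $d=3$ and $\frac12<\nu<1$. We need a bound on the rays that is uniform in $\nu$. Take $t=\tau e^{i\pi}$ and $\rho=\sqrt\tau e^{i\theta}$ in (\ref{scale}), and let $\theta\uparrow\frac\pi2$. Then $t\rho^{-2}\to1$. The densities $f_{t,\rho}$ are dominated by $\sigma^2\sqrt\tau\,|m^2-|k|^2/\tau|^{-\nu}$, which is admissible because $\nu<1$. They converge almost everywhere to a density whose argument is $-\frac\pi2$ for $|k|^2<m^2\tau$, and $-\frac\pi2+\nu\pi$ for $|k|^2>m^2\tau$. By (\ref{end1}),
\begin{equation}\label{ray}
|G(\tau e^{\pm i\pi})|\leq1,\qquad\tau>0 .
\end{equation}
By the continuity in $\nu$ noted in Step 1, (\ref{ray}) remains true for $\nu=1$. Moreover, we can let $\nu\uparrow1$ in both contour integrals in (\ref{invert}). Thus (\ref{Nprime}) holds for $\nu=1$, and the proof of (i) is complete.

To prove (ii), take $|\rho|^2=|t|$ and $\arg\rho=\frac25\arg t$ in (\ref{scale}), for $|\arg t|\leq\pi$. Then $|f_{t,\rho}(k)|\leq C|t|^{\frac12+\nu}|k|^{-2\nu}$, so that $G(t)-1=O(|t|^{\frac12+\nu})$ as $t\to0$. Subtract from (\ref{Nprime}) the same formula for $\sigma=0$, and shrink the arc to the origin. The result is
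\[
N'(\lambda)-N_0'(\lambda)=\frac1\pi\int_0^\infty e^{-\lambda\tau}(2\pi\tau)^{-3/2}\big(1-\re G(\tau e^{i\pi})\big)\,d\tau .
\]
The integrand is nonnegative by (\ref{ray}), and (ii) follows.

\step{5} We prove (iii). The measure $dN$ is tempered, and its Fourier transform coincides with $\Lambda(i\tau)$ for $\tau\neq0$. It therefore suffices to show that $G(i\tau)=O(\tau^{-n})$ as $\tau\to\infty$, for every $n$. Taking $\rho=e^{i\pi/4}$ in (\ref{scale}) we obtain
\[
|G(i\tau)|\leq E\exp\Big(-\frac12\int_{\R^2}|Y(k)|^2h(k)\,dk\Big),\qquad Y(k)=\int_0^\tau e^{ik\cdot X_s}ds,
\]
where $X$ is a Brownian bridge of duration $\tau$ and $h(k)=\sigma^2\re[-i(m^2-i|k|^2)^{-\nu}]$. Since $0<\nu\leq2$, the continuous function $h$ is positive for $k\neq0$. Put $\mathbf Y_k=(Y(k),Y(2k),\dots,Y(nk))\in\R^{2n}$. The integral in the exponent is at least a constant times the average of $|\mathbf Y_k|^2$ over $1\leq|k|\leq2$. By Jensen's inequality, it is enough to prove
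\begin{equation}\label{Y}
E\exp(-c|\mathbf Y_k|^2)\leq C\tau^{-n},\qquad1\leq|k|\leq2 .
\end{equation}

For $u\in\R^{2n}$ we have $u\cdot\mathbf Y_k=\int_0^\tau P_u(k\cdot X_s)ds$, where $P_u$ is the trigonometric polynomial without constant term whose coefficients are given by $u$. Divide $[0,\tau]$ into $\lfloor\tau\rfloor$ equal intervals and condition on the values of $X$ at their endpoints. The contributions of the intervals are then independent and bounded by $C|u|$. The sum of the squared increments of $X$ is stochastically dominated by that of a Brownian motion. Hence, for a large constant $K$, at least half of the increments have modulus at most $K$, except on an event of probability $e^{-c\tau}$.

For such an interval, the conditional variance of the contribution is at least $c|u|^2$. Indeed, by periodicity and compactness it suffices to see that it does not vanish for $u\neq0$. If it did, the integral of $P_u(k\cdot x_s)$ would be the same for all continuous paths $x$ with the given endpoints, and $P_u$ would be constant. It follows that, for some $\delta>0$,
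\[
|E(e^{iu\cdot\mathbf Y_k})|\leq e^{-c\tau|u|^2}+e^{-c\tau},\qquad|u|\leq\delta .
\]
By Esseen's concentration inequality, the probability that $\mathbf Y_k$ belongs to any given unit ball is at most $C\int_{|u|\leq\delta}|E(e^{iu\cdot\mathbf Y_k})|du\leq C\tau^{-n}$. Summing over a covering of $\R^{2n}$ by unit balls gives (\ref{Y}).
\end{proof}

\remark{1} For $d=3$ the potentials in Theorem \ref{main} are distributions. The upper restriction on $\nu$ comes from (\ref{q}), and we have not been able to treat continuous fields with short-range correlations in this dimension.

\section{The law of the self-intersection local time of the fBm}

In this section $d\geq1$, $\alpha=Hd<\frac32$, and $\widetilde L$ is the renormalized self-intersection local time of $B$ on $[0,1]$. Other time intervals reduce to this one by scaling.

\begin{theorem}\label{fbm}
There are constants $c,C>0$ such that for all real $y$
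\[
|E(e^{iy\widetilde L})|\leq C\exp(-c|y|^\vartheta),\qquad\vartheta=\frac{\min(1,\,Hd,\,2-2H)}{2-Hd}.
\]
Consequently, $\widetilde L$ has a $C^\infty$ density. This density is real analytic on $\R$ if and only if $Hd\geq1$.
\end{theorem}

We will use a decomposition of $B$ into independent local pieces. Fix a smooth function $\psi$ that is positive on $(-1,1)$ and zero elsewhere, and let $T\geq1$ be a power of $2$. By Lemma \ref{bumps} we may assume that on $[0,T]$
\begin{equation}\label{dec}
B_t=B'_t+\kappa\sum_{j\geq1}\sum_{k=1}^{2^jT-1}2^{-jH}\psi(2^jt-k)\,\zeta_{jk},
\end{equation}
where the $\zeta_{jk}$ are independent standard Gaussian vectors, independent of $B'$. For a dyadic interval $J$ with $|J|\leq1$, let $\beta_J$ be the sum of the terms of the series that are supported in $J$. It is a rescaled copy of $\beta:=\beta_{[0,1]}$. We denote by $t_J$ the left endpoint of $J$, by $J^-$ and $J^+$ its halves, and by $\|\cdot\|$ the supremum norm. The intervals $I=[i,i+1]\subset[0,T]$, $i\in\Z$, are called \textit{blocks}. Set
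\[
\omega_J=|J|^{-H}\Big(\sup_{t\in J}|B_t-B_{t_J}|+\|\beta_{J^-}\|+\|\beta_{J^+}\|\Big),\qquad\Omega_I^2=\sup_{j\geq0}\ 2^{-j}\!\!\!\sum_{J\subset I,\ |J|=2^{-j}}\!\!\!\omega_J^2 .
\]

\begin{proof}[Proof of Theorem \ref{fbm}]
Let $L_\varepsilon$ be given by (\ref{Leps}). We will find $u_0>0$ such that, for $|u|\leq u_0$ and all $T$,
\begin{equation}\label{goal}
\limsup_{\varepsilon\to0}|E(e^{iuL_\varepsilon})|\leq2\exp\big(-cT^{\min(1,2-2H)}\big)+\exp\big(-cu^2T^{\min(1,\alpha)}\big).
\end{equation}
By scaling, the left-hand side equals $|E\exp(iuT^{2-\alpha}\widetilde L)|$. For large $|y|$ we can write $y=uT^{2-\alpha}$ with $u_0/4\leq|u|\leq u_0$, and the stated bound follows. If $Hd\geq1$, then either $H\leq\frac12$ or $d=2$, and in both cases $\vartheta\geq1$. So the density is analytic. If $Hd<1$, then $\widetilde L$ is bounded below, and the density is not analytic. It remains to prove (\ref{goal}).

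\step{1} We first choose the scales. Let $K$ be as in Lemma \ref{regular}, and call a block \textit{regular} if $\Omega_I\leq K/2$. By that lemma, at most $T/4$ blocks are irregular, except on an event of probability $\exp(-cT^{\min(1,2-2H)})$. Let $K'$ be given by Lemma \ref{pair} for $K_1=2(K+\sqrt d)$. A dyadic interval $J$ is \textit{tame} if
\[
\sup_{t\in J}|B_t-\beta_{J^-}(t)-\beta_{J^+}(t)-B_{t_J}|\leq K|J|^H,\qquad\|\beta_{J^\pm}\|\leq K'|J^\pm|^H .
\]
This holds whenever $\omega_J\leq K$.

Let $\mathcal G$ be generated by $B'$ and by the $\zeta_{jk}$ that enter none of the $\beta_I$. We assign each block $I$ to the cube $Q$ of the unit grid that contains $B_{t_I}$. If $n=n_Q\geq1$ blocks are assigned to $Q$, let $\tau=\tau_Q$ be the power of $2$ such that
\[
\tfrac18n^{-1/\max(1,\alpha)}<\tau\leq\tfrac14n^{-1/\max(1,\alpha)} .
\]
Then $n\tau\geq\frac18$ and $n^{\min(1,\alpha)}\leq\tau^{-\alpha}\leq Cn$. The \textit{fine intervals} of $Q$ are the $n/(2\tau)$ dyadic intervals of length $\tau$ contained in the middle halves of its blocks. The \textit{cells} of $Q$ are the cubes of the grid $\tau^H\Z^d$ within distance $K$ of $Q$. There are at most $C_1\tau^{-\alpha}$ of them. All these objects are $\mathcal G$-measurable.

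\step{2} We show that the path visits many cells. Say that $Q$ is \textit{concentrated} if some union $U$ of at most $\delta\tau^{-\alpha}$ of its cells contains $B_{t_J}$ for at least $n/(16\tau)$ of its fine intervals $J$. Fix $U$. For a block $I$ of $Q$, let $X_I\in[0,1]$ be the proportion of its fine intervals with $B_{t_J}\in U$. Given $\mathcal G$, the $X_I$ are independent. By (\ref{lnd}), each $B_{t_J}$ has a conditional density bounded by a constant, so $E(X_I|\mathcal G)\leq C\delta$. Since $\delta^{-X_I}\leq1+X_I/\delta$,
\[
P\Big(\sum_IX_I\geq\frac n8\,\Big|\,\mathcal G\Big)\leq\delta^{n/8}(1+C)^n .
\]
There are at most $2^{C_1\tau^{-\alpha}}\leq C^n$ choices of $U$. Hence we can fix $\delta$ so that $Q$ is concentrated with conditional probability at most $e^{-4n}$. These events are conditionally independent for different cubes. By the exponential Markov inequality, the concentrated cubes have more than $T/4$ blocks in total with probability at most $e^{-T/4}(1+e^{-3})^T\leq e^{-3T/16}$.

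Put $\delta_1=1/(16C_1)$. A cell of $Q$ is \textit{heavy} if it contains $B_{t_J}$ for at least $\delta_1n\tau^{\alpha-1}$ tame fine intervals of $Q$. In a regular block, at least $1/(4\tau)$ fine intervals are tame, and their points $B_{t_J}$ lie in cells of $Q$. Suppose that at least half of the blocks of $Q$ are regular. This gives at least $n/(8\tau)$ such intervals, and the cells that are not heavy account for at most $n/(16\tau)$ of them. So, if $Q$ is not concentrated, it has more than $\delta\tau^{-\alpha}\geq\delta n^{\min(1,\alpha)}$ heavy cells.

Outside the two exceptional events, the cubes with a majority of irregular blocks have at most $T/2$ blocks, and the concentrated cubes have at most $T/4$. The remaining cubes have at least $T/4$ blocks. Hence the total number of heavy cells is at least $cT^{\min(1,\alpha)}$.

\step{3} We select separated clusters. Let $\mathcal G'$ be generated by $\mathcal G$, by the $\zeta_{jk}$ that enter no $\beta_{J^\pm}$ with $J$ fine, and by the events $\{\|\beta_{J^\pm}\|\leq K'|J^\pm|^H\}$ for $J$ fine. The points $B_{t_J}$, the tame fine intervals and the heavy cells are $\mathcal G'$-measurable.

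Split the cubes $Q$, and the cells of each $Q$, into a bounded number of residue classes, and keep the classes with the most heavy cells. In this way we retain a fixed proportion of the heavy cells, and any two retained cells are at distance at least $5K'$ times the larger of their side lengths. In each retained cell choose, by a fixed rule,
\[
r=\lceil\delta_1\tau^{\alpha-2}/8\rceil
\]
of the tame fine intervals that make it heavy. This is possible because $n\tau\geq\frac18$. We call these $r$ intervals a \textit{cluster}. Notice that $c\leq r\tau^{2-\alpha}\leq C$. The number $\mathcal N$ of clusters is $\mathcal G'$-measurable, and $\mathcal N\geq cT^{\min(1,\alpha)}$ outside the exceptional events.

Condition on $\mathcal G'$ and on the $\beta_{J^\pm}$ for the fine intervals that were not chosen. The remaining $\beta_{J^\pm}$ are independent rescaled copies of $\beta$ conditioned on $\|\beta\|\leq K'$. Whatever their values, the path stays within distance $2K'\tau^H$ of the cell on each chosen interval. Hence the pieces of path in different clusters are at distance at least $c/T$.

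\step{4} Under this conditioning, write $L_\varepsilon=F(\mathbf x,\mathbf y)$, where $\mathbf x$ collects the chosen $\beta_{J^-}$ and $\mathbf y$ the chosen $\beta_{J^+}$. Let $\mathbf x',\mathbf y'$ be independent copies. Two applications of the Cauchy-Schwarz inequality give
\[
|E(e^{iuF})|^4\leq E(e^{iuD}),\qquad D=F(\mathbf x,\mathbf y)-F(\mathbf x',\mathbf y)-F(\mathbf x,\mathbf y')+F(\mathbf x',\mathbf y').
\]
Only the interactions between a left half and a right half survive in $D$. Those between different clusters contribute at most $4T^2\sup_{|x|\geq c/T}p_\varepsilon(x)$, which tends to zero with $\varepsilon$. The rest of $D$ is a sum over the clusters of independent symmetric random variables of the form
\[
D_*=(\tau/2)^{2-\alpha}\sum_{i,j=1}^rM_{ij}.
\]
Here, after centering at the cell and rescaling, each $M_{ij}$ is as in Lemma \ref{pair} when $\varepsilon$ is small.

Exchanging the two copies on the $i$th left half changes the sign of the row $(M_{ij})_j$, and similarly for right halves and columns. So the law of $D_*$ is unchanged if $M_{ij}$ is multiplied by $\epsilon_i\epsilon'_j$, with independent random signs. Orthogonality, Khintchine's inequality for the resulting bilinear form, and Lemma \ref{pair} yield
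\[
E(D_*^2)\geq c(r\tau^{2-\alpha})^2\geq c,\qquad E(D_*^4)\leq C(r\tau^{2-\alpha})^4\leq C .
\]
Therefore $0\leq E(e^{iuD_*})\leq1-cu^2$ for $|u|\leq u_0$. We obtain
\[
|E(e^{iuL_\varepsilon}|\mathcal G')|^4\leq e^{-cu^2\mathcal N}+o(1),
\]
where the error is deterministic and tends to zero with $\varepsilon$. This proves (\ref{goal}).
\end{proof}

\remark{2} For $Hd\geq1$ it follows that the law of $\widetilde L$ is equivalent to the Lebesgue measure on $\R$. If $Hd>1$ and $H\leq\frac12$, then $\vartheta>1$ and the density is an entire function. We do not claim that the exponent $\vartheta$ is optimal.

\section{Appendix}

The first two lemmas are essentially known (see \cite{HNS2} and \cite{LG,Ma}, respectively). We prove them in the form that we need.

\begin{lemma}\label{expint}
If $\mu\geq0$ is admissible, then $E\exp(cI_\mu(rb))<\infty$ for all $c,r>0$.
\end{lemma}

\begin{proof}
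A finite measure gives a bounded functional. So it suffices to consider $\mathcal R([0,1])$, where $\mathcal R(J)=\int_J\int_J|b_t-b_s|^{-a}ds\,dt$ and $0<a<2$. The kernel is positive definite, and hence $\mathcal R(J_1\cup\dots\cup J_n)\leq n\sum_i\mathcal R(J_i)$. On each half of $[0,1]$, the increments of the bridge have a bounded density with respect to those of a Brownian motion $W$. Thus we may replace $b$ by $W$. By Jensen's inequality and Khasminskii's lemma,
\[
E\exp(\delta\mathcal R([0,1]))\leq E\exp\Big(2\delta\int_0^1|W_t|^{-a}dt\Big)<\infty
\]
for small $\delta$. By scaling, $\mathcal R([0,1])$ is at most $n^{a/2-1}$ times a sum of $n$ independent copies of itself. Taking $n$ large gives all exponential moments.
\end{proof}

\begin{lemma}\label{loop}
Let $d=2$. The random variables (\ref{ell}) converge in probability to a centered random variable $\ell$, and $\sup_{\varepsilon\leq1}E(e^{\delta|\ell_\varepsilon|})<\infty$ for some $\delta>0$.
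\end{lemma}

\begin{proof}
Consider first a planar Brownian motion $W$ on $[0,T]$. We follow \cite[Remark 3]{HNS}. By the Clark-Ocone formula, $L_\varepsilon-E(L_\varepsilon)$ is the It\^o integral of
\[
u_r=\int_r^T\int_0^r\nabla p_{\varepsilon+t-r}(W_r-W_s)\,ds\,dt,\qquad|u_r|\leq\frac1\pi\int_0^r\frac{ds}{|W_r-W_s|}.
\]
The last integral has Gaussian tails, by time reversal and It\^o's formula for $|W|$. By Jensen's inequality, $\int_0^T|u_r|^2dr$ has an exponential moment, uniformly in $\varepsilon$. Hence the same is true of $|L_\varepsilon-E(L_\varepsilon)|$. Moreover, $L_\varepsilon-E(L_\varepsilon)$ converges in $L^2$, and $E(L_\varepsilon)-\frac T{2\pi}\log\frac1\varepsilon$ has a limit.

Now regard $b$ as a loop and divide the time circle into three equal parts. The double integral in (\ref{ell}) is the sum of the corresponding integrals over the three arcs of length $\frac23$, minus the sum over the three arcs of length $\frac13$. On each arc the increments of $b$ have a bounded density with respect to those of $W$. The convergence and the bound follow, the latter by H\"older's inequality. Finally,
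\[
E(\ell_\varepsilon)=\frac1{4\pi}\int_0^1\frac{dr}{\varepsilon+r(1-r)}-\frac1{2\pi}\log\frac1\varepsilon\longrightarrow0 .
\]
\end{proof}

The remaining lemmas are used in Section 5.

\begin{lemma}\label{bumps}
The decomposition (\ref{dec}) holds in law, with a centered Gaussian process $B'$, for some $\kappa>0$ independent of $T$. Moreover, for $0<r\leq t\wedge(1-t)$,
\begin{equation}\label{lnd}
\Var\big(\beta^1(t)\,\big|\,\zeta_{11};\ \beta^1(s),\,|s-t|\geq r\big)\geq cr^{2H}.
\end{equation}
\end{lemma}

\begin{proof}
We have to show that the covariance of the series is dominated by that of $B$. Let $\varrho$ be a finitely supported signed measure on $[0,T]$. Both processes vanish at $0$, so we may assume that $\varrho$ has total mass zero. Then
\[
\Var\Big(\int B^1d\varrho\Big)=c_H\int_\R|\widehat\varrho(x)|^2|x|^{-1-2H}dx .
\]
The function $\sum_n|\widehat\psi(\cdot+2\pi n)|$ is bounded. By Parseval's identity for Fourier series and the Cauchy-Schwarz inequality,
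\[
\sum_k\Big|\int\psi(2^jt-k)\,\varrho(dt)\Big|^2\leq C2^{-j}\int_\R|\widehat\psi(2^{-j}x)|\,|\widehat\varrho(x)|^2dx .
\]
Since $\sum_j2^{-j(1+2H)}|\widehat\psi(2^{-j}x)|\leq C|x|^{-1-2H}$, the domination holds for small $\kappa$.

For (\ref{lnd}), choose $j$ and $k$ with $r/4<2^{-j}\leq r/2$ and $|2^jt-k|\leq\frac12$. Then $j\geq2$, and the corresponding term is supported in $(t-r,t+r)$. It is independent of the conditioning variables and of the other terms, and its variance at $t$ is at least $cr^{2H}$.
\end{proof}

\begin{lemma}\label{regular}
There are constants $K\geq1$ and $c>0$, independent of $T$, such that
\[
P\Big(\sum_I\Omega_I^2>\frac{K^2T}{16}\Big)\leq\exp\big(-cT^{\min(1,2-2H)}\big).
\]
\end{lemma}

\begin{proof}
Each $\omega_J$ is a seminorm of the Gaussian family $(B,\zeta)$, and $E(\omega_J^2)\leq C$. Put $\eta=(2H-1)_+<1$. We claim that on the unit ball of the Cameron-Martin space
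\begin{equation}\label{CM}
\sum_{|J|=2^{-j}}\omega_J^2\leq C(2^jT)^\eta .
\end{equation}
The terms $\beta_{J^\pm}$ involve disjoint sets of the $\zeta_{jk}$, so their total contribution is bounded. For the other terms, choose any points $t'_J\in J$. The covariance matrix of the variables $|J|^{-H}(B^1_{t'_J}-B^1_{t_J})$ is diagonal if $H=\frac12$. Otherwise its entries at distance $i$ from the diagonal are bounded by $C(1+i)^{2H-2}$. In all cases its operator norm is at most $C(2^jT)^\eta$, which proves (\ref{CM}).

Fix a block $I$ and write $\Omega_I=\sup_jF_j$, where $F_j^2$ is the average of $\omega_J^2$ at level $j$. By (\ref{CM}) for a single block and the Gaussian Poincar\'e inequality, $\Var(F_j)\leq C2^{-j(1-\eta)}$. Hence
\[
E(\Omega_I^2)\leq2\sup_j(EF_j)^2+2\sum_j\Var(F_j)\leq C .
\]
So the seminorm $(\sum_I\Omega_I^2)^{1/2}$ has mean at most $C\sqrt T$. By (\ref{CM}), its square is at most $C\sum_j2^{-j}(2^jT)^\eta\leq CT^\eta$ on the Cameron-Martin unit ball. The Gaussian concentration inequality gives the result.
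\end{proof}

\begin{lemma}\label{pair}
For each $K_1>0$ there are constants $K'\geq K_1$ and $c,C>0$ with the following property. Let $0<\varepsilon\leq1$, let $g_1,g_2$ be continuous paths on $[0,1]$ with $\|g_1\|,\|g_2\|\leq K_1$, and set
\[
\Phi(x,y)=\int_0^1\int_0^1p_\varepsilon\big(g_1(s)+x(s)-g_2(t)-y(t)\big)\,ds\,dt .
\]
Let $\beta_1,\dots,\beta_4$ be independent copies of $\beta$ conditioned on $\|\beta\|\leq K'$, and put
\[
M=\Phi(\beta_1,\beta_3)-\Phi(\beta_2,\beta_3)-\Phi(\beta_1,\beta_4)+\Phi(\beta_2,\beta_4).
\]
Then $E(M^2)\geq c$ and $E(M^4)\leq C$.
\end{lemma}

\begin{proof}
We first argue without the conditioning. For $s\in[0,1]^4$, let $\Sigma(s)$ be the covariance matrix of $(\beta^1(s_i))_{i\leq4}$. Bounding a Gaussian density by its maximum, we get
\[
E\big(\Phi(\beta_1,\beta_3)^4\big)\leq C\iint\det\big(\Sigma(s)+\Sigma(t)\big)^{-d/2}ds\,dt\leq C\Big(\int\det\Sigma(s)^{-d/4}ds\Big)^2 .
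\]
By (\ref{lnd}), $\det\Sigma(s)\geq c\prod_i\operatorname{dist}(s_i,\{0,1,s_1,\dots,s_{i-1}\})^{2H}$. The last integral is therefore finite, because $Hd<2$. So $E(M^4)\leq C$.

Let $\zeta_i$ be the coefficient $\zeta_{11}$ of $\beta_i$, and put $\chi(s)=\kappa2^{-H}\psi(2s-1)$, which is positive on $(0,1)$. The conditional expectation of $\Phi(\beta_1,\beta_3)$ given $\zeta_1=x$, $\zeta_3=y$ is
\[
\Psi(x,y)=\int_0^1\int_0^1p_{\varepsilon+v(s)+v(t)}\big(g_1(s)-g_2(t)+\chi(s)x-\chi(t)y\big)\,ds\,dt,
\]
where $c(s\wedge(1-s))^{2H}\leq v(s)\leq C$ by (\ref{lnd}). If $|x|,|y|\leq1$, then $\Psi(x,y)\geq c_1$ for a constant $c_1>0$. The integrand is bounded by the integrable function $C(v(s)v(t))^{-d/4}$. Hence, by dominated convergence, there is $R$, independent of $\varepsilon,g_1,g_2$, such that $\Psi(x,y)\leq c_1/4$ when one of $|x|,|y|$ is at most $1$ and the other is at least $R$. Also $\Psi\geq0$. On the event $\{|\zeta_1|,|\zeta_3|\leq1,\ |\zeta_2|,|\zeta_4|\geq R\}$ we thus have $E(M|\zeta_1,\dots,\zeta_4)\geq c_1/2$. This gives $E(M^2)\geq c$.

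By the fourth moment bound and the Cauchy-Schwarz inequality, both estimates survive the conditioning on $\max_i\|\beta_i\|\leq K'$ if $K'$ is large enough.
\end{proof}

\end{document}
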